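\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\iHom}{\underline{\operatorname{Hom}}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\hg}{\widehat{\mathfrak{g}}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\unit}{\mathbf{1}}
\newcommand{\St}{\mathrm{St}}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{subsection}

\begin{document}
\title{Tensor Ideals and Affine Vertex Algebras}
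\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\fg$ be a complex simple Lie algebra and let $k$ be a level for which $k+h^\vee$ is a positive rational number. We identify the ideals of the universal affine vertex algebra $V^k(\fg)$ with the tensor ideals of tilting modules at the opposite level. We deduce that, whether or not $k$ is admissible, the ordinary modules for the simple quotient $L_k(\fg)$ form a semisimple rigid braided tensor category, and we determine its simple objects and fusion rules. Along the way we prove that the Kazhdan--Lusztig category is rigid at every negative level and in every type.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Tensor ideals for a quantum group $U_\zeta(\fg)$ at a root of unity are controlled by the nilpotent cone $\NN$. Ostrik \cite{Ost} classified the thick tensor ideals of tilting modules by means of cells in the affine Weyl group, and Bezrukavnikov \cite{Bez} matched these with support varieties. Boe, Kujawa and Nakano \cite{BKN} treated all finite-dimensional modules. Coulembier, Etingof and Ostrik \cite{CEO} have since studied the finer notion of a tensor ideal of morphisms. As observed in \cite[Section 1.3]{BKN}, such results carry over to the affine Lie algebra $\hg$ at negative level through the equivalence of Kazhdan and Lusztig \cite{KL,Lus}.

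At a negative level the universal affine vertex algebra $V^k(\fg)$ is simple, so this geometry is visible only in its module category. When $\kappa=k+h^\vee$ is positive and rational, $V^k(\fg)$ usually has proper nonzero ideals \cite{GK}, and a basic problem is to find the modules for its simple quotient $L_k(\fg)$. For nonnegative integers $k$, and more generally for admissible $k$, the ordinary modules are known, they are completely reducible, and they form a braided tensor category \cite{Fin,Ara,CHY}. Outside the admissible range the answers have been obtained for particular algebras and levels, through explicit singular vectors, conformal embeddings or collapsing levels; see for instance \cite{AP,AM,AKMPP}. Complete reducibility (or finite length) appears as a hypothesis in the general theorem of Creutzig and Yang \cite{CY} on tensor structures at these levels.

\subsection{}
We show that the tensor ideals at negative level \emph{are} the ideals of the vertex algebra at positive level, and we use this to solve the problem above for ordinary modules. Write $\OO_{-\kappa}$ for the Kazhdan--Lusztig category of level $-\kappa-h^\vee$. For every $\fg$ and every positive rational $\kappa$ we prove the following.
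\begin{itemize}
\item[(i)] The category $\OO_{-\kappa}$ is rigid (Theorem~\ref{T:rigid}).
\item[(ii)] The ideals $I$ of $V^k(\fg)$ correspond bijectively to the tensor ideals $\II$ of the category $\bT$ of tilting modules in $\OO_{-\kappa}$. The finitely generated projective ordinary $V^k(\fg)/I$-modules form a category anti-equivalent to $\bT/\II$ (Theorem~\ref{T:ideals}).
\item[(iii)] Every ordinary $L_k(\fg)$-module is completely reducible. The simple module $L_\kappa(\lambda)$ of dominant highest weight $\lambda$ is an $L_k(\fg)$-module if and only if
\[
\sum_{\mu}\,[\Delta_\kappa(\mu):L_\kappa(\lambda)]\prod_{\alpha>0}\frac{\sin(\pi(\mu+\rho,\alpha)/\kappa)}{\sin(\pi(\rho,\alpha)/\kappa)}\neq 0,
\]
where $\Delta_\kappa(\mu)$ is the Weyl module (Theorem~\ref{T:simple}). The ordinary modules of finite length form a rigid braided tensor category, with the fusion rules of the semisimplification of $\bT$ (Theorem~\ref{T:fusion}).
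\end{itemize}
The sum in (iii) is finite, and its coefficients are given by Kazhdan--Lusztig polynomials \cite{KT}.

There are two obstacles. The first is that the rigidity theorem of \cite{KL,Lus} leaves out, depending on the type, some levels with small numerator (cf.\ \cite{Tan}). Small numerators are exactly what non-admissible levels have. We compare $\OO_{-\kappa}$ with $\OO_{-n\kappa}$ for large $n$, where the rigidity we need is easy. The comparison is not monoidal. However, after deforming the level, the rigidity of a Steinberg module becomes a bound on the order of vanishing of one scalar, and this bound can be transported. Rigidity of all modules then follows by a formal argument.

The second obstacle is to recognize, in categorical terms, when the fields of an ideal annihilate a module. For this we use the correlation functions of chiral differential operators on the group. They put coinvariants at the levels $\kappa$ and $-\kappa$ in perfect duality (Theorem~\ref{T:pairing}).

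\subsection{Connections to Earlier Work}
The duality between tilting modules at negative level and projective modules at positive level is due to Arkhipov and Soergel \cite{Ark,Soe}. Its relation to chiral differential operators appears in the work of Zhu \cite{Zhu}. McRae and Yang \cite{MY} made this duality monoidal for $\mathfrak{sl}_2$ at admissible levels, and Flake and Gruber \cite{FG} use Ringel duality to produce monoidal structures at positive level. The description of tensor ideals by morphisms out of the unit is Coulembier's \cite{Cou}. That $L_k(\fg)$ at non-admissible levels should be governed by tilting modules, or by cells, has been proposed by Arakawa, Creutzig and Kawasetsu \cite{ACK} and by Shan, Yan and Zhao \cite{SYZ}.

Our main proofs use the monoidal structure of \cite{KL}, but not the equivalence with the quantum group at a root of unity. That equivalence enters only in Section~\ref{S:quantum}, where we relate the ideals of $V^k(\fg)$ to nilpotent orbits. We do not treat modules which are not ordinary. In (iii) we identify the abelian category and the fusion rules, but we do not compare associativity constraints.

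\section{Preliminaries}

\subsection{Notation}
\begin{enumerate}
\item $\fg$: a complex simple Lie algebra, with simply connected group $G$, root system $\Phi\supset\Phi^+$, Weyl group $W$, Weyl vector $\rho$ and dual Coxeter number $h^\vee$.
\item $(-,-)$: the invariant form for which long roots have square length $2$.
\item $X\supset Q\supset Q^\vee$: the weight lattice, the root lattice, and the span of the vectors $2\alpha/(\alpha,\alpha)$. The set of dominant weights is $X_+$.
\item $E_\lambda$: the simple $\fg$-module of highest weight $\lambda\in X_+$. Its dual is $E_{\lambda^*}$.
\item $\chi[x]=\sum_w\operatorname{sgn}(w)e^{wx}/\sum_w\operatorname{sgn}(w)e^{w\rho}$ for $x\in X$.
\item $\hg=\fg[t,t^{-1}]\oplus\C K$. A module has \emph{shifted level} $c$ if $K$ acts by $c-h^\vee$. For $c\ne0$ the Sugawara operator is denoted by $L_0$.
\item $\kappa$: a positive rational number. We set $k=\kappa-h^\vee$.
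\item $d_c(\lambda)=\prod_{\alpha\in\Phi^+}\sin(\pi(\lambda+\rho,\alpha)/c)/\sin(\pi(\rho,\alpha)/c)$. This is a value of the character of $E_\lambda$, so it is an even holomorphic function of $c\neq 0$.
\end{enumerate}

\subsection{Module Categories}\label{SS:modules}
Let $c$ be a nonzero rational number. A smooth module $M$ of shifted level $c$ is \emph{ordinary} if it is a direct sum of finite-dimensional generalized $L_0$-eigenspaces $M_h$, with $M_{h-j}=0$ for each $h$ and all large integers $j$. These modules form an abelian category $\OO_c$, with the contragredient duality $D$. The Weyl module $\Delta_c(\lambda)$ is induced from the $\fg[t]$-module $E_\lambda$. Its lowest $L_0$-eigenvalue is $(|\lambda+\rho|^2-|\rho|^2)/2c$, and its simple quotient is $L_c(\lambda)$. Set $\nabla_c(\lambda)=D\Delta_c(\lambda^*)$. For $x\in\rho+X_+$ we write $\Delta[x]=\Delta_c(x-\rho)$, and similarly $L[x]$ and $\nabla[x]$.

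A \emph{Weyl flag} is a finite filtration whose sections are Weyl modules. A module in $\OO_c$ has one if and only if it is a finitely generated graded free module over $U(t^{-1}\fg[t^{-1}])$; to see this, induct on the rank using the submodule generated by a lowest eigenspace. Hence the category $\WW_c$ of modules with a Weyl flag is closed under direct summands and kernels of surjections.

For $c<0$ we use the following standard facts.
\begin{itemize}
\item[(O1)] \cite{KL,Soe} The category $\OO_c$ has finite length. It is a highest weight category with standard objects $\Delta[x]$ and costandard objects $\nabla[x]$, ordered by $|x|$. In particular $\unit=\Delta[\rho]$ is simple. The indecomposable tilting modules $T(\lambda)$ give a basis of the Grothendieck group, and every module is quasi-isomorphic to a bounded complex of tilting modules. We identify the Grothendieck group with $\Z[X]^W$ by $[\Delta[x]]=\chi[x]$.
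\item[(O2)] \cite{KK} Call the sets $\Omega=(Wx+cQ^\vee)\cap X$, for $x\in X$, the \emph{classes}. Then $\OO_c=\bigoplus_\Omega\OO_{c,\Omega}$, where $\OO_{c,\Omega}$ contains the $L[x]$ and $\Delta[x]$ with $x\in\Omega$.
\item[(O3)] \cite[Section 2]{GK} The Jantzen filtration $J^1\supseteq J^2\supseteq\cdots$ of $\Delta[x]$ begins with the radical, and $\sum_i[J^i]=\sum\chi[x-r\alpha]$. The sum is over the $\alpha\in\Phi^+$ and integers $j\geq1$ for which $r=2((x,\alpha)+jc)/(\alpha,\alpha)$ is a positive integer.
\end{itemize}

\subsection{Coinvariants and Tensor Products}\label{SS:coinvariants}
Fix distinct points $z_1,\dots,z_m\in\C$, and let $R$ be the ring of regular functions on $\mathbb{P}^1\setminus\{z_1,\dots,z_m\}$. For $M_i\in\OO_c$, let $\langle M_1,\dots,M_m\rangle$ be the space of coinvariants of $\fg\otimes R$ on $M_1\otimes_\C\cdots\otimes_\C M_m$. This is right exact in each variable. It is exact on $\WW_c$, and
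\[
\langle\Delta_c(\lambda_1),\dots,\Delta_c(\lambda_m)\rangle=(E_{\lambda_1}\otimes\cdots\otimes E_{\lambda_m})_\fg .
\]
Both statements hold because a product of Weyl modules is freely generated by its lowest eigenspace over the currents vanishing at $\infty$. Inserting the vacuum vector gives $\langle M,N\rangle\cong\langle\Delta_c(0),M,N\rangle$. If $N$ is finitely generated, then $\langle M,N\rangle^*\cong\Hom(M,DN)$.

Let $c<0$. The following facts are proved in \cite[Parts I, II and Section 28]{KL}; see \cite{Lus,Hua} for the types which are not simply laced. They hold for all $c<0$.
\begin{itemize}
\item[(T1)] The category $\OO_c$ has a braided monoidal structure $\otimes$, with unit $\unit$ and twist $e^{2\pi iL_0}$. There are natural isomorphisms $\Hom(M_1\otimes M_2,DM_3)\cong\langle M_1,M_2,M_3\rangle^*$, and the unit constraint is given by inserting the vacuum.
\item[(T2)] If $M,N\in\WW_c$, then $M\otimes N\in\WW_c$ and $[M\otimes N]=[M][N]$.
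\end{itemize}
Thus $\Hom(M\otimes N,\unit)\cong\Hom(M,DN)$, and $-\otimes N$ has the right adjoint $\iHom(N,-)=D(N\otimes D(-))$. In particular $\otimes$ is right exact. If $Z$ is rigid with dual $Z^\vee$, then adjunction gives $D(Z\otimes M)\cong Z^\vee\otimes DM$. Together with (T2) this shows:
\begin{equation}\label{E:rigidtilting}
\text{if $Z,Z^\vee\in\WW_c$, then $Z\otimes-$ is exact and preserves projective and tilting modules.}
\end{equation}

\subsection{Deforming the Level}\label{SS:deform}
Let $A=\C\{s\}$ be the ring of convergent power series and $v$ its valuation. For $c<0$, let $\WW_{c,A}$ be the category of $A\otimes\hg$-modules of shifted level $c+s$ with a flag by the deformed Weyl modules $\Delta_A[x]$. Write $\bar M=M/sM$. We will need the following.
\begin{itemize}
\item[(D1)] The category $\WW_{c,A}$ consists of the standardly filtered objects in a highest weight category over $A$ (cf.\ \cite[Section 4]{Rou}). In particular $\operatorname{End}\Delta_A[x]=A$, flags can be ordered so that $|x|$ decreases weakly from the submodules to the quotients, and tilting modules lift to $\WW_{c,A}$. The $A$-module $\Ext^1(M,N)$ is finitely generated. Hence if $\Ext^1(\bar M,\bar N)=0$, then $\Ext^1(M,N)=0$ and every map $\bar M\to\bar N$ lifts. So the decomposition (O2) also holds in $\WW_{c,A}$.
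\item[(D2)] \cite[Sections 29, 31]{KL} The braided monoidal structure and the twist are defined on $\WW_{c,A}$, compatibly with $M\mapsto\bar M$.
\item[(D3)] \cite{Dri,KL} Over the fraction field of $A$ one obtains the Drinfeld category at a generic level. It is a semisimple ribbon category, in which $\Delta_A(\lambda)$ has dimension $d_{c+s}(\lambda)$.
\end{itemize}
Let $\nu_c(x)$ be the number of $\alpha\in\Phi^+$ with $(x,\alpha)\in c\Z$. The sine function has simple zeros, so for $x\in\rho+X_+$,
\begin{equation}\label{E:valuation}
v\big(d_{c+s}(x-\rho)\big)=\nu_c(x)-\nu_c(\rho).
\end{equation}

\subsection{Tensor Ideals}\label{SS:ideals}
Let $\bT$ be a $\C$-linear rigid braided category. A \emph{tensor ideal} $\II$ is a family of subspaces $\II(T,T')\subseteq\Hom(T,T')$ which is closed under composing and tensoring with arbitrary morphisms. A morphism $T\to T'$ lies in $\II$ exactly when the corresponding morphism $\unit\to T'\otimes T^\vee$ does. By \cite[Theorem 3.1.1]{Cou}, the assignment $\II\mapsto\II(\unit,-)$ is a bijection from tensor ideals to subfunctors of $\Hom(\unit,-)$.

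The product $\II\JJ$ is spanned by the composites $g\circ f$ with $g\in\II$ and $f\in\JJ$. It is also the tensor ideal generated by the morphisms $g\otimes f$, since $g\otimes f=(g\otimes1)(1\otimes f)$ and $g\circ f$ is a contraction of $g\otimes f$.

\section{Projectivity Results at Negative Level}

\subsection{Steinberg Modules}
Call $x\in X$ \emph{special} for $c$ if $(x,\alpha)\in c\Z$ for all roots $\alpha$. If one element of a class is special, then all are.

\begin{lemma}\label{L:special}
Let $c<0$ and let $\Omega$ be a class of special weights. Then $\OO_{c,\Omega}$ is semisimple. Every object in the corresponding summand of $\WW_{c,A}$ is a direct sum of Weyl modules.
\end{lemma}

\begin{proof}
Let $x\in\Omega\cap(\rho+X_+)$ and $\alpha\in\Phi^+$, and write $(x,\alpha)=-ac$ with $a\in\Z$. The terms of (O3) belonging to $\alpha$ have $0<j<a$. The involution $j\mapsto a-j$ permutes them and replaces $x-r\alpha$ by $s_\alpha(x-r\alpha)$. Their sum is therefore zero, and $\Delta[x]=L[x]=\nabla[x]$. The first claim follows because $\Ext^1(\Delta[x],\nabla[y])=0$, and the second follows from (D1).
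\end{proof}

Fix an integer $b>1$ such that $\sigma=b\rho$ is special for $\kappa$, and set
\[
\St=\Delta[\sigma]\in\OO_{-\kappa}.
\]
This module is simple, projective and self-dual, and it is not the unit.

\subsection{Changing the Level}
Let $n>1$ be an integer such that $\ell=(n-1)\kappa$ is an integer. If $\beta\in Q^\vee$, then $n\kappa\beta\in X$ if and only if $\kappa\beta\in X$. So for each class $\Omega$ at the shifted level $-\kappa$, the set $n\Omega$ is a class at the shifted level $-n\kappa$. The following functor is a translation functor of the kind used in \cite{KT}. We include a proof because we need it over $A$.

\begin{prop}\label{P:translation}
There is an equivalence $\Theta:\OO_{-n\kappa,n\Omega}\to\OO_{-\kappa,\Omega}$ with $\Theta\Delta[nx]\cong\Delta[x]$ and $\Theta\nabla[nx]\cong\nabla[x]$. It lifts to an exact $A$-linear functor between the corresponding summands of $\WW_{-n\kappa,A}$ and $\WW_{-\kappa,A}$, with $\Theta\Delta_A[nx]\cong\Delta_A[x]$.
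\end{prop}

\begin{proof}
The weights $-(n-1)x$ with $x\in\Omega$ lie in a single orbit of $W\ltimes\ell Q^\vee$. Let $H$ be the integrable highest weight module of (unshifted) level $\ell$ whose extremal weights restrict to this orbit. By \cite[Proposition 11.4]{Kac} there is a constant $c_H$ such that, whenever the $\fg$-weight $\xi$ occurs in $H_h$,
\[
\varepsilon(h,\xi):=h-|\xi|^2/2\ell-c_H\geq0 .
\]
Equality holds exactly for the extremal weights, which have multiplicity one.

For $M\in\OO_{-n\kappa,n\Omega}$, the module $M\otimes_\C H$ has shifted level $-\kappa$. The operator $C=L_0\otimes1+1\otimes L_0-L_0$ commutes with $\hg$ and preserves the finite-dimensional graded pieces. Set
\[
c_0=c_H+|\rho|^2/2n\kappa-|\rho|^2/2\kappa,
\]
and let $\Theta M$ be the generalized $c_0$-eigenspace of $C$. This defines an exact functor to $\OO_{-\kappa}$.

The module $\Delta[nx]\otimes_\C H$ has an exhaustive $C$-stable filtration whose sections are induced from the $\fg$-modules $E_{nx-\rho}\otimes H_h$. By Brauer's formula such a $\fg$-module has character $\sum_\xi\dim(H_h)_\xi\,\chi[nx+\xi]$. The eigenvalue of $C$ attached to the term $y=nx+\xi$ is
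\[
-\frac{|nx|^2-|\rho|^2}{2n\kappa}+h+\frac{|y|^2-|\rho|^2}{2\kappa}
=c_0+\varepsilon(h,\xi)+\frac{n}{2\ell}\,|y-x|^2 .
\]
This equals $c_0$ for exactly one term, namely the extremal weight with $\xi=-(n-1)x$, and then $y=x$. Hence $\Theta\Delta[nx]\cong\Delta[x]$.

Since $A$ is Henselian, we can repeat the construction over $A$, taking the summand on which $C-c_0$ is locally nilpotent modulo $s$. The same filtration gives $\Theta\Delta_A[nx]\cong\Delta_A[x]$. Applying the argument to $-\Omega$ and $DH$ and dualizing gives $\Theta\nabla[nx]\cong\nabla[x]$.

The other composition factors $L[ny]$ of $\Delta[nx]$ have $|y|<|x|$. For these, $\Theta L[ny]$ is a quotient of $\Delta[y]$ and does not involve $L[x]$. Therefore $\Theta L[nx]\ne0$, and $\Theta$ does not kill the nonzero map $\Delta[nx]\to\nabla[nx]$. It follows that $\Theta$ is bijective on all the groups $\Ext^i(\Delta[nx],\nabla[ny])$. The standard objects generate the bounded derived category, as do the costandard objects. So $\Theta$ is a derived equivalence, and, being exact, it is an equivalence.
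\end{proof}

\section{Rigidity}

\subsection{A Criterion}
\begin{lemma}\label{L:criterion}
Let $c<0$ and $\lambda\in X_+$, and set $Y=\Delta_A(\lambda)\otimes\Delta_A(\lambda^*)$. There is a surjection $e:Y\to\unit$ whose kernel has a Weyl flag. Suppose that some $\iota:\unit\to Y$ satisfies $v(e\iota)\le v(d_{c+s}(\lambda))$. Then $\Delta_A(\lambda)$ is rigid in $\WW_{c,A}$, with dual $\Delta_A(\lambda^*)$.
\end{lemma}

\begin{proof}
By (T2) the unit occurs once in a flag of $Y$, and by (D1) it can be placed at the top. This gives $e$. Let $e':\Delta_A(\lambda^*)\otimes\Delta_A(\lambda)\to\unit$ be the composite of $e$ with the braiding. The two zigzag composites formed from $\iota$ and $e'$ are endomorphisms of Weyl modules, hence elements of $A$. Compute them over the fraction field using (D3). There they are equal to the same scalar $z$, and $e\iota=u\,z\,d_{c+s}(\lambda)$, where $u$ is a unit of $A$ coming from the twist. The hypothesis forces $v(z)=0$. Thus $e'$ and $z^{-1}\iota$ are an evaluation and a coevaluation.
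\end{proof}

\subsection{Very Negative Levels}
From now on take $n$ so large that the following holds at the shifted level $-n\kappa$. For each fundamental weight $\omega$ and each nontrivial constituent $E_\mu$ of $E_\omega\otimes E_{\omega^*}$, the lowest $L_0$-eigenvalue of $\Delta(\mu)$ lies strictly between $-1$ and $0$.

Then the map $e$ of Lemma~\ref{L:criterion} splits for $\lambda=\omega$, as one sees by separating eigenvalues modulo $\Z$. So the modules $\Delta_A(\omega)$ are rigid. For $\mu\in X_+$, let $Z_\mu\in\WW_{-n\kappa,A}$ be a tensor product of such modules whose highest weights add up to $\mu$. It is rigid with dual $Z_{\mu^*}$, and the classes $[\bar Z_\mu]$ form a basis of $\Z[X]^W$.

\begin{lemma}\label{L:divisible}
In $\OO_{-n\kappa}$ the modules $\Delta[n\sigma]\otimes\bar Z_\mu$ are projective. So is every tilting module whose class is divisible by $\chi[n\sigma]$.
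\end{lemma}

\begin{proof}
The weight $n\sigma$ is special for $n\kappa$. By Lemma~\ref{L:special} and \eqref{E:rigidtilting}, the modules $\Delta[n\sigma]\otimes\bar Z_\mu$ are projective and tilting. Their classes span the ideal generated by $\chi[n\sigma]$. The classes of the indecomposable tilting modules are linearly independent. Hence each indecomposable summand of a tilting module with class in this ideal is a summand of some $\Delta[n\sigma]\otimes\bar Z_\mu$.
\end{proof}

\subsection{}
We now transport information back to the shifted level $-\kappa$.

\begin{prop}\label{P:steinberg}
The module $\St$ is rigid and is its own dual. For every $M\in\OO_{-\kappa}$, the module $\St\otimes M$ is projective and injective.
\end{prop}

\begin{proof}
Work first in $\WW_{-n\kappa,A}$ and put $Z=Z_{n\sigma-n\rho}$. The module $\Delta_A[n\sigma]$ occurs in a flag of $\Delta_A[n\rho]\otimes Z$, so it is a direct summand by Lemma~\ref{L:special}. Under adjunction, the projection and the inclusion give maps
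\begin{equation}\label{E:partialtrace}
\Delta_A[n\rho]\longrightarrow\Delta_A[n\sigma]\otimes Z^\vee\longrightarrow\Delta_A[n\rho].
\end{equation}
Their composite $a\in A$ is the partial trace over $Z$ of the idempotent defining the summand. Taking full traces over the fraction field gives
\[
a\cdot d_{-n\kappa+s}(n\rho-\rho)=d_{-n\kappa+s}(n\sigma-\rho).
\]
Since $\nu_{n\kappa}(nx)=\nu_\kappa(x)$, it follows from \eqref{E:valuation} that
\[
v(a)=\nu_\kappa(\sigma)-\nu_\kappa(\rho)=v\big(d_{-\kappa+s}(\sigma-\rho)\big).
\]

Project \eqref{E:partialtrace} to the class of $n\rho$ and apply $\Theta$. We obtain maps $\unit\to P\to\unit$ in $\WW_{-\kappa,A}$ with composite $a$. Here $\bar P$ is projective, by Lemma~\ref{L:divisible} and Proposition~\ref{P:translation}. By (D1), the map $P\to\unit$ lifts through the surjection $e:\Delta_A[\sigma]\otimes\Delta_A[\sigma]\to\unit$. This yields $\iota$ with $e\iota=a$. Now Lemma~\ref{L:criterion} shows that $\Delta_A[\sigma]$, and hence $\St$, is rigid and self-dual.

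Let $T\in\OO_{-\kappa}$ be tilting, and write $[T]=\sum_\xi m_\xi e^\xi$. By \eqref{E:rigidtilting} the module $\St\otimes T$ is tilting. Its class is $\sum_\xi m_\xi\chi[\sigma+\xi]$. Under the equivalences $\Theta$ it corresponds to a tilting module in $\OO_{-n\kappa}$ with class
\[
\sum_\xi m_\xi\,\chi[n\sigma+n\xi]=\chi[n\sigma]\cdot\sum_\xi m_\xi e^{n\xi}.
\]
That module is projective by Lemma~\ref{L:divisible}. So $\St\otimes T$ is projective. It is also injective, being dual to $\St\otimes DT$.

Finally let $M$ be arbitrary. By (O1) and the exactness of $\St\otimes-$, the module $\St\otimes M$ is the only cohomology of a bounded complex of projective-injective modules. Such a complex splits, and the result follows.
\end{proof}

\subsection{The Rigidity Theorem}
\begin{theorem}\label{T:rigid}
For every positive rational $\kappa$, the category $\OO_{-\kappa}$ is rigid. The subcategory $\bT$ of tilting modules is closed under tensor products and duals, and $\Delta_{-\kappa}(\lambda)$ has dimension $d_\kappa(\lambda)$.
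\end{theorem}

\begin{proof}
We proceed in four steps.

\smallskip\noindent
(1) \emph{The tensor product is exact.} The surjections $\St\otimes\St\otimes M\to M$ show that there are enough projectives. They also show that a projective $P$ is a summand of $\St\otimes\St\otimes P$. By Proposition~\ref{P:steinberg}, $P\otimes N$ is then projective for every $N$. Thus $\Hom(P,\iHom(N,-))$ is exact for every projective $P$, and so $\iHom(N,-)=D(N\otimes D(-))$ is exact.

\smallskip\noindent
(2) \emph{A module $M$ whose $\fg$-weights lie in $Q$ is a quotient of a rigid module.} Let $\lambda\in X_+\cap Q$. Since $E_{\sigma-\rho}$ is nontrivial and self-dual, $E_\lambda$ occurs in one of its tensor powers. Hence $L(\lambda)$ is a subquotient of some $\St^{\otimes j}$. By Proposition~\ref{P:steinberg}, the functor $\St\otimes-$ splits all short exact sequences. So $\St\otimes L(\lambda)$ is a summand of $\St^{\otimes(j+1)}$, and $\St\otimes M$ is a direct sum of such modules. Therefore $\St\otimes\St\otimes M$ is rigid.

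\smallskip\noindent
(3) \emph{Every indecomposable module $M$ is rigid.} Let $\mathrm{ev}:DM\otimes M\to\unit$ be the canonical map. It is nonzero, hence surjective. Set $Y=M\otimes DM$ and $E=\iHom(M,M)$, and let $\gamma:Y\to E$ be adjoint to the surjection $1\otimes\mathrm{ev}:Y\otimes M\to M$.

The $\fg$-weights of $Y$ lie in $Q$. By (2) there is a surjection $Z\to Y$ with $Z$ rigid, and this gives a surjection $Z\otimes M\to M$. By (1) the induced map
\[
Z\otimes E\cong\iHom(M,Z\otimes M)\longrightarrow E
\]
is surjective. It is adjoint to the composite
\[
Z\otimes E\otimes M\longrightarrow M\otimes DM\otimes E\otimes M\longrightarrow M\otimes DM\otimes M\longrightarrow M .
\]
The map $DM\otimes E\otimes M\to\unit$ occurring here has the form $\mathrm{ev}\circ(g\otimes1)$ for a unique $g:DM\otimes E\to DM$. Consequently our surjection factors as
\[
Z\otimes E\longrightarrow Y\otimes E\xrightarrow{1\otimes g}Y\xrightarrow{\gamma}E,
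\]
and $\gamma$ is surjective. Since $E=DY$ has the same length as $Y$, the map $\gamma$ is an isomorphism.

Compose the canonical map $\unit\to E$ with $\gamma^{-1}$. The resulting map $\unit\to M\otimes DM$ satisfies the zigzag identity for $M$ by construction. The identity for $DM$ follows, because an endomorphism of $DM$ is determined by its composite with $\mathrm{ev}$.

\smallskip\noindent
(4) \emph{Tilting modules and dimensions.} The closure of $\bT$ under tensor products now follows from \eqref{E:rigidtilting}. Let $T$ be tilting, and lift $T$ and $DT$ to $\WW_{-\kappa,A}$. The evaluation and coevaluation of $T$ are maps between tilting modules, so they lift by (D1). Their zigzag composites are invertible, since they are so modulo $s$. Thus the lift of $T$ is rigid. By (D2) and (D3),
\[
\dim T=\sum_\mu(T:\Delta(\mu))\,d_\kappa(\mu).
\]
Dimension is additive on exact sequences, and tilting modules span the Grothendieck group. This proves the last assertion.
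\end{proof}

\section{Comparison of Positive and Negative Level}

\subsection{Chiral Differential Operators}
Let $\DD$ be the vertex algebra of chiral differential operators on $G$ at level $k$. We recall its properties from \cite{AG,GMS}; see also \cite{Zhu}. It is graded by the nonnegative integers. It contains $\C[G[[t]]]$ as a commutative vertex subalgebra, and $\DD_0=\C[G]$. It carries two commuting families of $\fg$-currents, of shifted levels $\kappa$ and $-\kappa$, whose nonnegative modes act on $\C[G[[t]]]$ by left and right translation respectively. For either family, $\DD$ is the $\hg$-module induced from $\C[G[[t]]]$.

For $M\in\WW_{-\kappa}$ set
\[
FM=\Hom_{\hg}(M,\DD),
\]
where homomorphisms are taken for the action of shifted level $-\kappa$. The other action makes $FM$ a module of shifted level $\kappa$. The next result is the duality of \cite{Ark,Soe}, in the form that we need.

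\begin{prop}\label{P:ringel}
\begin{itemize}
\item[(a)] $F$ is an anti-equivalence of exact categories $\WW_{-\kappa}\to\WW_\kappa$, with $F\Delta_{-\kappa}(\lambda)\cong\Delta_\kappa(\lambda^*)$.
\item[(b)] Every module in $\OO_\kappa$ is a sum of quotients of finitely generated projective modules. These projective modules are precisely the $FT$ with $T\in\bT$.
\item[(c)] $FT(\lambda^*)$ is the projective cover of $L_\kappa(\lambda)$, and $(T(\lambda^*):\Delta_{-\kappa}(\mu^*))=[\Delta_\kappa(\mu):L_\kappa(\lambda)]$.
\end{itemize}
\end{prop}

\begin{proof}
(a) Write $\DD=U(t^{-1}\fg[t^{-1}])\otimes\C[G[[t]]]$ using the first action. Under the second action, $G[[t]]$ acts only on the last factor, so $\DD$ is an injective $G[[t]]$-module. By Frobenius reciprocity, $F$ is exact on $\WW_{-\kappa}$ and
\[
F\Delta_{-\kappa}(\lambda)=U(t^{-1}\fg[t^{-1}])\otimes E_\lambda^*=\Delta_\kappa(\lambda^*).
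\]
Exchanging the two actions gives a functor in the other direction. The evaluation maps from the identity functors to the two composites are isomorphisms on Weyl modules, hence on all modules with a Weyl flag.

(b) All $L_0$-eigenvalues on a module $M\in\OO_\kappa$ are nonnegative. So $M_h$ is killed by the part $U_{>h}$ of degree greater than $h$ in $U=U(t\fg[t])$. Let $P'\in\WW_\kappa$ be induced from the $\fg[t]$-module $(U/U_{>h})\otimes E_\lambda$. Then $\Hom(P',M)$ is the space of $\fg$-maps from $E_\lambda$ to the vectors of $M$ killed by $U_{>h}$. The operator $L_0$ acts on this functor, and therefore defines an endomorphism of $P'$. Its generalized $h$-eigenspace is a summand of $P'$ which represents the exact functor $M\mapsto\Hom_\fg(E_\lambda,M_h)$. This proves the first claim, and it shows that finitely generated projective modules lie in $\WW_\kappa$.

Since $\WW_\kappa$ is closed under kernels of surjections, a module $P\in\WW_\kappa$ is projective if and only if $\Ext^1(P,\Delta_\kappa(\mu))=0$ for all $\mu$. For $P=FT$ this says that $\Ext^1(\Delta_{-\kappa}(\mu^*),T)=0$ for all $\mu$, which means that $T$ is tilting.

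(c) The module $FT(\lambda^*)$ is indecomposable and projective, and it surjects onto $\Delta_\kappa(\lambda)$. Both multiplicities are equal to $\dim\Hom(\Delta_{-\kappa}(\mu^*),T(\lambda^*))$.
\end{proof}

\subsection{Duality of Coinvariants}
\begin{theorem}\label{T:pairing}
For $M_1,\dots,M_m\in\WW_{-\kappa}$ there is a natural isomorphism
\[
\langle FM_1,\dots,FM_m\rangle\cong\langle M_1,\dots,M_m\rangle^*,
\]
which is compatible with inserting the vacuum.
\end{theorem}

\begin{proof}
Let $\int:\DD\to\C$ be the projection onto $\DD_0=\C[G]$ followed by the Haar integral. For $f_1,\dots,f_m\in\DD$, the correlation function
\[
\beta(f_1,\dots,f_m)=\int Y(f_1,z_1)\cdots Y(f_m,z_m)|0\rangle
\]
is rational, with poles only on the diagonals. We evaluate it at the points fixed in Section~\ref{SS:coinvariants}.

Let $a(z)=\sum_j a_{(j)}z^{-j-1}$ be a current from either family. We have $\int\circ\,a_{(j)}=0$ for $j\le0$; this holds by degree for $j<0$ and by invariance of the Haar integral for $j=0$. So inserting $a(z)$ into $\beta$ gives a rational function of $z$ with poles only at the $z_i$, which vanishes to order two at $\infty$. Multiply it by an element of $R$ and sum the residues. This shows that $\beta$ is invariant under both actions of $\fg\otimes R$. Hence
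\[
(\phi_1\otimes\cdots\otimes\phi_m,\ u_1\otimes\cdots\otimes u_m)\longmapsto\beta\big(\phi_1(u_1),\dots,\phi_m(u_m)\big)
\]
defines a natural pairing between $\langle FM_1,\dots,FM_m\rangle$ and $\langle M_1,\dots,M_m\rangle$. The vacuum of $F\unit$ is the map sending the vacuum of $\unit$ to $|0\rangle$. So the pairing is compatible with inserting the vacuum.

Suppose that $M_i=\Delta_{-\kappa}(\lambda_i)$, and take $u_i\in E_{\lambda_i}$ and $\phi_i\in E_{\lambda_i}^*$. Then the $\phi_i(u_i)\in\C[G]$ are matrix coefficients, and $\beta$ is the Haar integral of their product. This is the standard perfect pairing between $(\bigotimes E_{\lambda_i}^*)_\fg$ and $(\bigotimes E_{\lambda_i})_\fg$. The general case follows by induction on the lengths of the flags, because $F$ and both coinvariant functors are exact on modules with a Weyl flag.
\end{proof}

\section{Classification of Ideals and Ordinary Modules}

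\subsection{The Action of an Ideal}
Set $V=V^k(\fg)$. As a $\hg$-module $V=\Delta_\kappa(0)=F\unit$, and the ideals of $V$ are its submodules. For an ideal $I$ and $M\in\OO_\kappa$, let $IM$ be the submodule spanned by the vectors $a_{(j)}u$ with $a\in I$, $u\in M$ and $j\in\Z$. The ordinary $V/I$-modules are the $M\in\OO_\kappa$ with $IM=0$.

\begin{lemma}\label{L:action}
Let $M\in\OO_\kappa$ and $N\in\WW_\kappa$. In $\langle V,M,N\rangle\cong\langle M,N\rangle$, the image of $\langle I,M,N\rangle$ equals the image of $\langle IM,N\rangle$.
\end{lemma}

\begin{proof}
After a M\"obius transformation the three points are $1,0,\infty$. A functional on $\langle M,N\rangle$ is a homomorphism $\phi:M\to DN$. The corresponding functional on $\langle V,M,N\rangle$ is
\[
a\otimes u\otimes u'\longmapsto\sum_j\phi(a_{(j)}u)(u').
\]
For homogeneous $a,u,u'$ at most one term of the sum is nonzero. So this functional vanishes on $\langle I,M,N\rangle$ if and only if $\phi(IM)=0$. Hence the two images have the same annihilator.
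\end{proof}

\subsection{Classification of Ideals}
\begin{theorem}\label{T:ideals}
Let $\kappa=k+h^\vee$ be a positive rational number, and let $\bT$ be the category of tilting modules in $\OO_{-\kappa}$. There is an isomorphism of lattices
\[
\{\text{ideals of }V^k(\fg)\}\longrightarrow\{\text{tensor ideals of }\bT\},\qquad I\longmapsto\II,
\]
determined by $\II(\unit,T)=\{f\mid \operatorname{im}(Ff)\subseteq I\}$. It has the following properties.
\begin{itemize}
\item[(a)] A morphism $g:T\to T'$ lies in $\II$ if and only if $\operatorname{im}(Fg)\subseteq I\,FT$.
\item[(b)] The functor $T\mapsto FT/I\,FT$ is an anti-equivalence from $\bT/\II$ to the category of finitely generated projective objects among the ordinary $V/I$-modules.
\item[(c)] $L_\kappa(\lambda)$ is a $V/I$-module if and only if the identity of $T(\lambda)$ is not in $\II$.
\item[(d)] Products of ideals correspond to products of tensor ideals.
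\end{itemize}
\end{theorem}

\begin{proof}
We use the following remark several times. Suppose that a submodule $M'\subseteq M$ is the sum of the images of maps $u_i:P_i\to M$, and that $P$ is finitely generated and projective. Then
\begin{equation}\label{E:sum}
\Hom(P,M')=\sum_iu_i\circ\Hom(P,P_i).
\end{equation}
By \eqref{E:sum} and Proposition~\ref{P:ringel}, the submodules of $V$ correspond bijectively to the subfunctors of $T\mapsto\Hom(FT,V)=\Hom(\unit,T)$. By Theorem~\ref{T:rigid}, $\bT$ is a rigid braided category. So these subfunctors correspond to tensor ideals, by Section~\ref{SS:ideals}.

(a) Set $N=F(DT')$. Theorem~\ref{T:pairing} gives isomorphisms, natural in $T$,
\begin{equation}\label{E:twopoint}
\langle FT,N\rangle\cong\langle T,DT'\rangle^*\cong\Hom(T,T')\cong\Hom(FT',FT).
\end{equation}
We compute the two images in Lemma~\ref{L:action} for $M=FT$.

First, $I\,FT$ is a sum of images of maps from projective modules. By naturality and \eqref{E:sum}, the image of $\langle I\,FT,N\rangle$ corresponds under \eqref{E:twopoint} to $\Hom(FT',I\,FT)$.

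Second, $I$ is the sum of the images of the maps $Ff$, where $S\in\bT$ and $f\in\II(\unit,S)$. By Theorem~\ref{T:pairing} and (T1), the map $\langle FS,FT,N\rangle\to\langle V,FT,N\rangle$ induced by $Ff$ is identified with
\[
\Hom(S\otimes T,T')\longrightarrow\Hom(T,T'),\qquad g'\longmapsto g'\circ(f\otimes1).
\]
The images of these maps lie in $\II(T,T')$. They exhaust it: given $g\in\II(T,T')$, take $S=T'\otimes DT$, let $f$ correspond to $g$, and let $g'=1\otimes\mathrm{ev}$. So the image of $\langle I,FT,N\rangle$ corresponds to $\II(T,T')$. Lemma~\ref{L:action} now gives (a).

(b) The modules $FT/I\,FT$ are projective among the ordinary $V/I$-modules, and they generate that category. By (a),
\[
\Hom(FT'/I\,FT',\,FT/I\,FT)=\Hom(FT',\,FT/I\,FT)\cong\Hom(T,T')/\II(T,T').
\]
Since idempotents lift in finite-dimensional algebras, every summand of a module $FT/I\,FT$ is again of this form. This proves (b).

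(c) The module $FT(\lambda^*)$ has the simple head $L_\kappa(\lambda)$. So $I$ kills $L_\kappa(\lambda)$ if and only if $I\,FT(\lambda^*)\neq FT(\lambda^*)$. By (a), this means that the identity of $T(\lambda^*)$ is not in $\II$. The same condition holds for the dual $T(\lambda)$, and conversely.

(d) Let $J$ correspond to $\JJ$. Then $IJ$ is the sum of the submodules $(Ff)(I\,FT)$ with $f\in\JJ(\unit,T)$. By (a), it is the sum of the images of the maps $F(g\circ f)$ with $g\in\II(T,T')$. By \eqref{E:sum}, it corresponds to $\II\JJ$.
\end{proof}

\subsection{The Simple Affine Vertex Algebra}
For $\lambda\in X_+$ set
\[
\delta_\kappa(\lambda)=\sum_{\mu\in X_+}[\Delta_\kappa(\mu):L_\kappa(\lambda)]\,d_\kappa(\mu).
\]
By Theorem~\ref{T:rigid} and Proposition~\ref{P:ringel}(c), this is the dimension of $T(\lambda^*)$, and hence that of $T(\lambda)$.

\begin{theorem}\label{T:simple}
Let $\fg$ be a complex simple Lie algebra, and let $\kappa=k+h^\vee$ be a positive rational number. Every ordinary $L_k(\fg)$-module is completely reducible. The simple ordinary modules are the $L_\kappa(\lambda)$ with $\lambda\in X_+$ and $\delta_\kappa(\lambda)\ne0$.
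\end{theorem}

\begin{proof}
The maximal ideal $I$ of $V$ corresponds to the maximal proper tensor ideal $\II$ of $\bT$, which consists of the negligible morphisms. By Theorem~\ref{T:rigid}, $\bT$ lies in an abelian ribbon category, so its nilpotent endomorphisms have trace zero. By \cite[Theorem 2.6]{EO}, $\bT/\II$ is therefore semisimple. Its simple objects are the $T(\lambda)$ of nonzero dimension, they remain pairwise nonisomorphic, and the other $T(\lambda)$ become zero. Theorem~\ref{T:ideals}(c) now gives the list of simple modules.

Suppose that $\delta_\kappa(\lambda)\ne0$, and let $P=FT(\lambda^*)/I\,FT(\lambda^*)$. Then
\[
[P:L_\kappa(\mu)]=\dim\Hom(FT(\mu^*),P)=\dim\Hom_{\bT/\II}(T(\lambda^*),T(\mu^*)).
\]
This is $1$ for $\mu=\lambda$ and $0$ otherwise, so $P=L_\kappa(\lambda)$. Every ordinary $L_k(\fg)$-module is a sum of quotients of such modules $P$, and is thus completely reducible.
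\end{proof}

As an illustration, let $\fg=\mathfrak{sl}_N$ and let $m$ be the numerator of $\kappa$. For a fundamental weight $\omega_i$, the number $\delta_\kappa(\omega_i)=d_\kappa(\omega_i)$ is a Gaussian binomial coefficient. So $L_\kappa(\omega_i)$ is an $L_k(\fg)$-module exactly when the residue of $i$ modulo $m$ is at most that of $N$. For $k=-1$ this gives $i\in\{1,N-1\}$, and for $N=2m$ and $k=-m$ it gives $i=m$. These agree with the calculations in \cite{AP,AM}.

\subsection{Fusion Rules}
\begin{theorem}\label{T:fusion}
Let $\kappa=k+h^\vee$ be a positive rational number. The ordinary $L_k(\fg)$-modules of finite length form a rigid braided tensor category under the fusion product $\boxtimes$. If $\delta_\kappa(\lambda)$ and $\delta_\kappa(\mu)$ are nonzero, then
\[
L_\kappa(\lambda)\boxtimes L_\kappa(\mu)\cong\bigoplus_{\delta_\kappa(\nu)\ne0}L_\kappa(\nu)^{\oplus N_{\lambda\mu}^\nu},
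\]
where $N_{\lambda\mu}^\nu$ is the multiplicity of $T(\nu)$ as a direct summand of $T(\lambda)\otimes T(\mu)$.
\end{theorem}

\begin{proof}
Creutzig and Yang \cite{CY} prove that this category carries the vertex-algebraic braided tensor structure whenever the ordinary modules are completely reducible. That hypothesis is Theorem~\ref{T:simple}. The fusion coefficients are the dimensions of the spaces of three-point coinvariants.

Let $I$ be the maximal ideal, let $T_1,T_2,T_3\in\bT$, and put $P_i=FT_i/I\,FT_i$. By Theorem~\ref{T:pairing} and (T1),
\[
\langle FT_1,FT_2,FT_3\rangle\cong\Hom(T_1\otimes T_2\otimes T_3,\unit).
\]
By right exactness and Theorem~\ref{T:ideals}(a), $\langle P_1,P_2,P_3\rangle$ is the quotient of this space by the span of the maps which factor through a morphism of $\II$ in one of the three variables. This span lies in $\II$. Conversely, an element of $\II(T_1\otimes T_2\otimes T_3,\unit)$ factors through the corresponding morphism $T_3\to D(T_1\otimes T_2)$, which lies in $\II$. Therefore
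\[
\langle P_1,P_2,P_3\rangle\cong\Hom_{\bT/\II}(T_1\otimes T_2\otimes T_3,\unit).
\]
Taking $T_1=T(\lambda^*)$, $T_2=T(\mu^*)$ and $T_3=T(\nu)$ gives the fusion rules.

By (T2), the length of $M^{\boxtimes j}$ consequently grows at most exponentially in $j$. Moreover $L_k(\fg)$ is self-contragredient, so $\Hom(M\boxtimes N,L_k(\fg))\cong\Hom(M,DN)$. A semisimple braided category with these two properties is rigid, by the theorem of Etingof and Penneys \cite{EP}.
\end{proof}

\section{Connections with Quantum Groups}\label{S:quantum}

\subsection{}
We finish by describing the meaning, for vertex algebras, of the geometry in \cite{Ost,Bez,BKN}. Let $r^\vee$ be the lacing number of $\fg$. Let $\ell$ be an odd integer greater than the Coxeter number, prime to $3$ in type $G_2$, and set $\kappa=\ell/2r^\vee$. Assume that $\ell$ lies in the range where \cite{KL,Lus} give a braided equivalence between $\OO_{-\kappa}$ and the finite-dimensional modules for $U_\zeta(\fg)$, with $\zeta$ of order $\ell$. This is the setting of \cite[Section 1.3]{BKN}.

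Write $\mathcal{V}(T)\subseteq\NN$ for the support variety of $T\in\bT$ over the small quantum group. By \cite{Ost,Bez}, each $\mathcal{V}(T(\lambda))$ is the closure of a nilpotent orbit, and every orbit closure occurs (cf.\ \cite[Section 8]{BKN}). Call a proper ideal $\mathfrak{p}$ of $V^k(\fg)$ \emph{prime} if $IJ\subseteq\mathfrak{p}$ implies $I\subseteq\mathfrak{p}$ or $J\subseteq\mathfrak{p}$.

\begin{cor}
Let $k=\ell/2r^\vee-h^\vee$, with $\ell$ as above.
\begin{itemize}
\item[(a)] There is an injection $Z\mapsto I_Z$ from the closed $G$-stable subsets of $\NN$ to the ideals of $V^k(\fg)$, such that $I_{Z\cup Z'}=I_Z+I_{Z'}$ and $I_{Z\cap Z'}=I_ZI_{Z'}$. The module $L_\kappa(\lambda)$ is killed by $I_Z$ if and only if $\mathcal{V}(T(\lambda))\not\subseteq Z$.
\item[(b)] The prime ideals of $V^k(\fg)$ are in bijection with the nilpotent orbits in $\fg$.
\end{itemize}
\end{cor}

\begin{proof}
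(a) Let $\II_Z$ be the tensor ideal of morphisms which factor through a tilting module supported in $Z$, and let $I_Z$ be the ideal given by Theorem~\ref{T:ideals}. The identity of $T(\lambda)$ lies in $\II_Z$ exactly when $\mathcal{V}(T(\lambda))\subseteq Z$. This gives injectivity and, by Theorem~\ref{T:ideals}(c), the last assertion. The formula for unions holds because each $\mathcal{V}(T(\lambda))$ is irreducible. The inclusion $\mathcal{V}(T\otimes T')\subseteq\mathcal{V}(T)\cap\mathcal{V}(T')$ shows that $\II_Z\II_{Z'}\subseteq\II_{Z\cap Z'}$. The reverse inclusion holds because $\II_{Z\cap Z'}$ is generated by identity morphisms.

(b) By Theorem~\ref{T:ideals}(d), the prime ideals of $V^k(\fg)$ correspond to the prime tensor ideals of $\bT$. These are in bijection with the nilpotent orbits, by \cite[Section 5]{CEO} together with \cite{Cou2}.
\end{proof}

\end{document}
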